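\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Single-Exponential Beltway Reconstruction\\ via Additive Combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The beltway problem asks for $n$ points on a circle, given the unlabeled multiset of their pairwise distances. The best worst-case bound we know of is the $O(n^n\log n)$ of Skiena, Smith, and Lemke's backtracking algorithm [SoCG'90]. We obtain:
\begin{itemize}
\item The first single-exponential algorithm. It finds all solutions deterministically in $2^{O(n)}$ time and polynomial space.
\item A subexponential algorithm whenever no distance is repeated $\Omega(n)$ times. If $\lambda$ is the largest multiplicity, the running time is $2^{O(n^{1-\delta}\lambda^{\delta})}$ for an absolute constant $\delta>0$.
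\item Time $2^{O(n^{2/3}\log^{4/3}n)}$ when all oriented distances are distinct.
\end{itemize}
The algorithms work in every abelian group, so they also recover a periodic point set in any dimension from its autocorrelation. They adapt the covering strategy that Chan and Lewenstein [STOC'15] introduced for 3SUM.
\end{abstract}

\section{Introduction}

\subsection{Motivation: Reconstructing Points on a Circle}

Two classical problems ask us to recover a point set from distances whose endpoints have been forgotten.
\begin{itemize}
\item In the \emph{turnpike} problem the points lie on a line. The largest unexplained distance must involve one of the two extreme points. This leaves two choices per point and gives an $O(2^nn\log n)$-time algorithm~\cite{SSL90,LSS03}. Integer instances can also be solved in pseudopolynomial time by factoring a polynomial~\cite{RS82,LW88}.
\item In the \emph{beltway} problem the points lie on a circle. There are no extreme points, and polynomials modulo $x^N-1$ do not factor uniquely, so both methods break down. Backtracking takes $O(n^n\log n)$ time~\cite{SSL90,LSS03}.
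\end{itemize}
Later work on the beltway problem includes pruning rules~\cite{Fom16}, nonconvex optimization~\cite{HD21,ELB18}, and a method based on factoring ideals in cyclotomic fields~\cite{HS04}; see~\cite{HD21} for a survey. To our knowledge, none of it gives a worst-case bound of $2^{o(n\log n)}$. It has thus remained open whether the circle, like the line, admits a single-exponential algorithm.

We state the problem for an arbitrary abelian group $G$.

\begin{description}
\item[The Beltway Problem:] Given a finitely supported function $r$ on $G$, find all sets $A\subseteq G$ of size $n$ such that $r(d)=|\{(a,b)\in A\times A: a-b=d\}|$ for every $d$.
\end{description}

Several familiar tasks take this form:
\begin{itemize}
\item For a circle of length $\ell$, take $G=\R/\ell\Z$. Each given distance $d$ contributes the differences $d$ and $-d$, and $r(0)=n$. This is also the idealized model for sequencing cyclic peptides by mass spectrometry~\cite{HD21}.
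\item For a torus $G$, the function $r$ is the Patterson function of a crystal with $n$ identical atoms per cell~\cite{Pat44}. The task is then crystallographic phase retrieval.
\item If $r$ is constant away from $0$, the solutions are the difference sets of $G$ with the given parameters.
\end{itemize}

\subsection{New Result}

Write $\lambda=\max_{d\ne0}r(d)$, so that $1\le\lambda\le n$ for $n\ge2$. We charge unit cost for group operations and equality tests. For integer inputs, the bit complexity is larger by a factor polynomial in the input length.

\begin{theorem}\label{thm-main}
There is an absolute constant $\delta>0$ such that, in every abelian group, all solutions to the beltway problem can be listed up to translation in $2^{O(n^{1-\delta}\lambda^\delta)}$ deterministic time and polynomial space. In particular, the time is always $2^{O(n)}$, and it is $2^{o(n)}$ when $\lambda=o(n)$.
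\end{theorem}

A solution may be listed more than once. The result is asymptotic: our proof gives $\delta=1/22000$ and a very large constant in the exponent.

\subsection{Technique: Covering by Repeated Extraction}

After a translation, $A$ lies in the support $D$ of $r$, which has at most $n^2$ elements. Exhaustive search costs $\Theta(\log n)$ bits per point because $D$ is so much larger than $A$. We would like to replace $D$ by a set of size $O(n)$.

Our plan comes from Chan and Lewenstein's work on clustered 3SUM~\cite{CL15}. They use the Balog--Szemer\'edi--Gowers (BSG) Theorem~\cite{BS94,Gow01} to extract a piece with a near-linear-size sumset from whatever is still uncovered. After polynomially many rounds in $1/\alpha$, only an $\alpha$ fraction remains. The pieces are processed by convolution and the remainder by brute force. We build a cover of the same shape for the \emph{unknown} set $A$.

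The BSG Theorem itself cannot supply our pieces, since it needs many additive coincidences and $A$ may have none. We prove a replacement, the Extraction Theorem, which rests on a dichotomy for the uncovered part $B\subseteq A$.
\begin{itemize}
\item Suppose $B$ has noticeable Fourier mass at frequencies where $\hat r$ is large. These frequencies are known from the input. Filtering a small sample of $B$ through them locates a much larger piece of $B$.
\item Otherwise, we use the fact that $r$ is known exactly. For a candidate $c$, consider the equations $c-b=a-a'$ with $b\in B$ and $a,a'\in A$. We can estimate their number in two ways: by sampling $b$ and looking up $r(c-b)$, or by sampling all of $b,a,a'$. If $c\in A$, there are $|B|$ trivial solutions with $a=c$ and $a'=b$. The first estimate includes them, and the second misses them unless $c$ itself is sampled. This gap reveals $c$. Removing the large frequencies keeps the number of false positives near-linear.
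\end{itemize}
Iterating gives a set of size $\alpha^{-O(1)}n$ that contains $A$ and is computed from $O(\alpha n)$ of its points. As in~\cite{CL15}, the polynomial dependence on $\alpha$ matters. It lets us guess the points for $\alpha$ inside the cover for $\alpha/2$, at a cost of $O(\alpha n\log(1/\alpha))$ bits, and these costs sum to $O(n)$.

We borrow several other ideas. Describing a superset by a small ``fingerprint'' is the container method~\cite{KW82,BMS15,ST15}, which was applied to Sidon sets in~\cite{KLRS15}. Approximating convolutions by sampling is due to Croot and Sisask~\cite{CS10}. Our one-sided tail bound is a variant of Feige's inequality~\cite{Fei06}. Nonlinear convolution identities have also long been used heuristically in crystallography~\cite{Say52}.

\subsection{Other Consequences of the Technique}

\begin{itemize}
\item For every $\varepsilon>0$, in $O(2^{\varepsilon n})$ time we can list sets of size $O_\varepsilon(n)$ such that each solution, suitably translated, lies in one of them (Theorem~\ref{thm-cont}).
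\item Every abelian group has at most $2^{O(n^{1-\delta}\lambda^\delta)}$ difference sets of size $n$ and index $\lambda$ (Corollary~\ref{cor-ds}).
\item For $\lambda=1$, a short direct argument gives time $2^{O(n^{2/3}\log^{4/3}n)}$ (Theorem~\ref{thm-sidon}).
\end{itemize}

\section{Ingredients: The Covering Corollary and the Filter Lemma}\label{sec-ing}

We reject the input unless $r$ is nonnegative and symmetric, $r(0)=n$, and $\sum_d r(d)=n^2$. From now on a \emph{solution} is required to contain $0$, so every solution is a subset of $D$. Our algorithms verify each set before reporting it. In the analysis we may therefore fix a solution $A$ and show that it is found. Let $f=1_A$.

For finitely supported real functions on $G$, we write $\tilde g(x)=g(-x)$, and use $*$ for convolution and $\|\cdot\|$ for the $\ell_2$ norm. Fourier transforms $\hat g$ are taken with $G$ discrete, and $\int$ is the average over the dual group. Then $r=f*\tilde f$, and $Q:=\hat r=|\hat f|^2$ satisfies $0\le Q\le n^2$ and $\int Q=n$. A \emph{$p$-sample} of a set contains each element independently with probability $p$. We write $[m]=\{1,\ldots,m\}$.

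The first ingredient separates the large frequencies from the rest. It is proved in Section~\ref{sec-filter}.

\begin{lemma}{\bf (Filter Lemma)}\ \
For every integer $1\le L\le n$, there are finitely supported rational functions $\psi$ and $\omega=1_{\{0\}}-\psi$, depending only on $r$ and $L$, such that
\[ 0\le\hat\psi\le1,\qquad \hat\psi\,Q\le Ln,\qquad \textstyle\int\hat\omega\le 1/L. \]
Their values on $D+D+D+D$ have polynomially many bits and can be tabulated in $2^{O(\sqrt n\log n)}$ time and polynomial space.
\end{lemma}

We use the filters through two \emph{probes}. Let $w$ be supported on a set $W\subseteq D$, with $|w|\le1$ and $\|w\|^2\le n$. Let $S$ be a $q$-sample of $W$, let $S_0$ be a $p$-sample of $W$, and let $S_1,S_2$ be $p$-samples of $A$, all independent. Put $g_0=w1_{S_0}/p$, $g_1=1_{S_1}/p$, and $g_2=1_{S_2}/p$. The \emph{linear probe} and the \emph{cubic probe} are
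\[ x=\omega*(w1_S/q),\qquad y=\psi*g_0*(r-g_1*\tilde g_2). \]
Given the tables, the samples, and the values of $w$ on the samples, both can be evaluated on $D$ in polynomial time. For the analysis, define
\[ h=\omega*w,\qquad e=\omega*g_0,\qquad u=(g_0-e)*f,\qquad v=(g_0-e)*\tilde g_2. \]

\begin{lemma}{\bf (Probe Lemma)}\ \ If $L\ge1/p$, then
\begin{itemize}
\item[\rm (i)] $\|h\|^2\le\ip hw\le n$, \ $\Ex\|x-h\|^2\le n/(qL)$, \ and \ $\Ex\|e\|^2\le\|h\|^2+n/(pL)$;
\item[\rm (ii)] $\Ex\|u\|^2,\ \Ex\|v\|^2\le 2Ln^2/p$, \ and \ $\Ex\|y\|^2\le 3Ln^3/p^2$;
\item[\rm (iii)] for every $c\in G$,
\begin{equation}\label{eq-y}
y(c)=\sum_{a\in A}u(c+a)\,(1-g_2(a))+\sum_{a\in A}v(c-a)\,(1-g_1(a)).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The first claim of (i) follows from $0\le\hat\omega\le1$ and Parseval's identity. Both $x$ and $e$ have mean $h$, and each is a sum of independent multiples of translates of $\omega$. Their total variances are at most $\|w\|^2\|\omega\|^2/q$ and $\|w\|^2\|\omega\|^2/p$. Since $\|\omega\|^2\le\int\hat\omega\le1/L$, part (i) follows.

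For (ii), note that $g_0-e=\psi*g_0$ and $\int\Ex|\hat g_0|^2=\Ex\|g_0\|^2\le n/p$. For $i=1,2$ we have $\Ex\hat g_i=\hat f$ and $\Ex|\hat g_i|^2\le Q+n/p$. Since $\hat\psi^2(Q+n/p)\le2Ln$, the bounds on $u$ and $v$ follow by independence. Moreover,
\[ \hat\psi^2\,\Ex\bigl|Q-\hat g_1\overline{\hat g_2}\bigr|^2\le\hat\psi^2\bigl((Q+n/p)^2-Q^2\bigr)\le 2Ln^2/p+n^2/p^2\le3Ln^2/p, \]
which gives the bound on $y$.

For (iii), expand $r-g_1*\tilde g_2=f*(\tilde f-\tilde g_2)+\tilde g_2*(f-g_1)$.
\end{proof}

The main ingredient plays the role that the BSG Theorem has in~\cite{CL15}. Below, $\alpha_0>0$ is a sufficiently small absolute constant, and $\alpha\le\alpha_0$ is a power of $2$ with $\alpha^{-110}\le n$. ``Computable'' means computable in polynomial time from $r$ and the filter table for $L=\alpha^{-75}$, with no access to $A$ or $B$.

\begin{theorem}{\bf (Extraction Theorem)}\ \
There is a computable map $Y_\alpha$ from quadruples of subsets of $D$ to subsets of $D$, sending the empty quadruple to $\emptyset$, with the following property. For every solution $A$ and every $B\subseteq A$ with $|B|\ge\alpha n$, there is a quadruple $\sigma$ of subsets of $A$ such that $Y=Y_\alpha(\sigma)$ satisfies
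\begin{itemize}
\item[\rm (i)] $|Y|\le\alpha^{-84}n$,
\item[\rm (ii)] $|Y\cap B|\ge\alpha^{25}n$, and
\item[\rm (iii)] the total size of $\sigma$ is at most $\alpha|Y\cap B|$.
\end{itemize}
\end{theorem}

Condition (iii) says that each extraction finds far more points than it is given. The theorem holds for every large $B$, so it can be applied repeatedly.

\begin{corollary}{\bf (Covering Corollary)}\ \
There is a computable map $X_\alpha$ from subsets of $D\times[5\alpha^{-25}]$ to subsets of $D$ with the following property. Every solution $A$ has a \emph{fingerprint} $F\subseteq A\times[5\alpha^{-25}]$ with
\[ |F|\le2\alpha n,\qquad A\subseteq X_\alpha(F),\qquad |X_\alpha(F)|\le\alpha^{-110}n. \]
\end{corollary}

Both statements are proved in Section~\ref{sec-extract}. We also use the standard fact that an $M$-element set has at most $(3M/k)^k$ subsets of size at most $k$, for $1\le k\le M$.

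\section{The Beltway Problem in $2^{O(n)}$ Time}

\subsection{The Main Algorithm}

Let $i_0$ be a constant with $2^{-i_0}\le\alpha_0$.

\begin{theorem}\label{thm-cont}
For every integer $i\ge i_0$, we can enumerate subsets of $D$, each of size at most $2^{110i}n$, such that every solution is contained in one of them. This takes $2^{O(i2^{-i}n+\sqrt n\log n)}$ time and polynomial space.
\end{theorem}
\begin{proof}
Let $J\ge i$ be the smallest integer with $2^{110J}\ge n$. We explore the following search tree depth first.
\begin{description}
\item[Step 0:] Set $X_J=D$, so that $|X_J|\le n^2\le2^{110J}n$. Tabulate the filters for $L=2^{75j}$, for $i\le j<J$.

There are $O(\log n)$ tables, and together they cost $2^{O(\sqrt n\log n)}$ time.

\item[Step 1:] For $j=J-1,\ldots,i$, let $\alpha=2^{-j}$. Branch over all $F\subseteq X_{j+1}\times[5\alpha^{-25}]$ with $|F|\le2\alpha n$, and set $X_j=X_\alpha(F)$. Abandon the branch if $|X_j|>2^{110j}n$.

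The choice of $J$ ensures $\alpha^{-110}\le n$. The set $F$ is chosen from a ground set of size $2^{O(j)}n$, so there are $2^{O(j2^{-j}n)}$ branches at level $j$.

\item[Step 2:] Output $X_i$.
\end{description}
If $A\subseteq X_{j+1}$, then the fingerprint of $A$ for $\alpha=2^{-j}$ is among the branches, and on that branch $A\subseteq X_j$. By induction, some output contains $A$. The tree has $2^{O(n\sum_{j\ge i}j2^{-j})}=2^{O(i2^{-i}n)}$ leaves and polynomial work per node.
\end{proof}

\subsection{Application to the Beltway Problem}

\begin{corollary}\label{cor-exp}
All solutions can be listed in $2^{O(n)}$ time and polynomial space.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm-cont} with $i=i_0$. Each of the $2^{O(n)}$ sets produced has size $O(n)$, so we can test all of its $n$-element subsets.
\end{proof}

\section{Instances Without Popular Distances}

When $\lambda$ is small, distinct translates of $A$ are almost disjoint. The probes are then accurate enough to replace the exhaustive search in Corollary~\ref{cor-exp}.

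\subsection{The Main Algorithm}

\begin{theorem}\label{thm-refine}
Let $\beta$ be a sufficiently small power of $2$ with $\lambda\le\beta^{198}n$. Given $X\subseteq D$ with $|X|\le n/\beta$, we can list all solutions contained in $X$ in $2^{O(\beta n\log(1/\beta)+\sqrt n\log n)}$ time and polynomial space.
\end{theorem}
\begin{proof}
Note that $n\ge\beta^{-198}$. Set
\[ p=\beta^{10},\quad \eta=\beta^{17},\quad q=\beta^{37},\quad L=\beta^{-72},\quad \theta=\beta^{98}. \]
We first describe a process that approximates a solution $A\subseteq X$ with the help of short \emph{hints}. The algorithm will try all possible hints.

The process maintains $\mu:X\to[0,1]$, initially zero. Let $w=f-\mu$. In each round we obtain a function $z$ on $X$ with $\|z\|^2\le U$ and $\ip zw\ge V>0$, where $U$ and $V$ depend only on which case below applies. We replace $\mu$ by $\mu+(V/U)z$, truncated to $[0,1]$. This decreases $\|w\|^2$ by at least $V^2/U$, which we call the \emph{gain}. In particular, $\|w\|^2\le n$ throughout. We use the probes with $W=X$. A hint consists of the samples, together with the values of $f$ on them. While $\|w\|^2\ge\beta n$, we use the first applicable case.

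\begin{description}
\item[Case 1: $\ip w\mu\le-\beta n/2$.] Take $z=-\mu$, $U=n/\beta$, and $V=\beta n/2$. The gain is $\beta^3n/4$ and no hint is needed.

\item[Case 2: $\ip hw\ge\eta n$.] By the Probe Lemma and Markov's inequality, some sample has $|S|\le3\beta^{36}n$ and $\|x-h\|^2\le3\beta^{35}n$. Let $z$ be the restriction of $x$ to $X$. We may take $U=4n$ and $V=\eta n/2$, so the gain is $\beta^{34}n/16$.

\item[Case 3: otherwise.] Let $z$ be the restriction of $y$ to $X$, truncated to $[-4n/\beta,4n/\beta]$, and take $U=16n^3/\beta^3$. We claim that some samples of total size at most $9\beta^9n$ achieve $V=\beta^2n^2/8$. The gain is then $\beta^7n/1024$.
\end{description}

\paragraph{Proof of the claim.}
In Case 3 we have $\ip wf=\|w\|^2+\ip w\mu\ge\beta n/2$. The Probe Lemma also gives $\Ex\|e\|^2\le2\eta n$. Define
\[ \Delta^-=\{d:|X\cap(d+A)|\ge\theta n\},\qquad \Delta^+=\{t:|X\cap(t-A)|\ge\theta n\}. \]
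Two distinct translates of $A$ share at most $\lambda$ points. Hence for any $k\le2/(\beta\theta)$ distinct translates, the sizes of their intersections with $X$ sum to at most $n/\beta+k^2\lambda/2\le n/\beta+2n<2n/\beta$. It follows that $|\Delta^-|<2/(\beta\theta)$. The same argument applies to translates of $-A$, so
\begin{equation}\label{eq-heavy}
\sum_{d\in\Delta^-}|X\cap(d+A)|+\sum_{t\in\Delta^+}|X\cap(t-A)|\le4n/\beta.
\end{equation}
Let $\rho^-=w*\tilde f$ and $\rho^+=w*f$. We compare $z$ with
\[ y_0(c)=\sum_{t\in\Delta^+}\rho^+(t)f(t-c)+\sum_{d\in\Delta^-}\rho^-(d)f(c-d). \]
Since $|w|\le1_X$, inequality~\eqref{eq-heavy} gives $|y_0|\le4n/\beta$. Since $0\in\Delta^-$,
\[ \ip{y_0}w=\sum_{t\in\Delta^+}\rho^+(t)^2+\sum_{d\in\Delta^-}\rho^-(d)^2\ge\ip wf^2\ge\beta^2n^2/4. \]

For $c\in X$, call a term of~\eqref{eq-y} \emph{heavy} if it is in the first sum with $c+a\in\Delta^+$, or in the second sum with $c-a\in\Delta^-$. By~\eqref{eq-heavy} there are at most $4n/\beta$ heavy terms over all $c\in X$. Call $c$ \emph{spoiled} if, for one of its heavy terms, $a$ belongs to the corresponding sample ($S_2$ or $S_1$). If $c$ is not spoiled, then $|z(c)-y_0(c)|\le|y(c)-y_0(c)|$. Thus $\Ex\sum_{c\in X}|z(c)-y_0(c)|$ is at most the sum of three contributions.
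\begin{itemize}
\item \emph{Spoiled points.} Their expected number is at most $4pn/\beta$, and each contributes at most $8n/\beta$. The total is $O(\beta^8n^2)$.
\item \emph{Heavy terms at unspoiled points.} These equal $u(t)$ or $v(d)$, where $y_0$ has $\rho^+(t)$ or $\rho^-(d)$. The values $(g_0*f)(t)$ and $(g_0*\tilde g_2)(d)$ have means $\rho^+(t)$ and $\rho^-(d)$. Each is a sum of $n$ independent terms of variance at most $1/p^2$. By Cauchy--Schwarz, $|(e*f)(t)|$ and $|(e*\tilde g_2)(d)|$ have expectation at most $n\sqrt{2\eta/p}$. So each heavy term has expected error at most $\sqrt n/p+n\sqrt{2\eta/p}=O(\beta^{3.5}n)$. The total is $O(\beta^{2.5}n^2)$.
\item \emph{The other terms.} Given $S_0$, those in the first sum of~\eqref{eq-y} are independent with mean zero. The variances of their sums, added over $c\in X$, are at most
\[ \frac1p\sum_{t\notin\Delta^+}u(t)^2\,|X\cap(t-A)|\le\theta n\|u\|^2/p. \]
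This has expectation at most $2\theta Ln^3/p^2=2\beta^6n^3$. By Cauchy--Schwarz over $X$, the contribution is $O(\beta^{2.5}n^2)$. For the second sum, condition on $S_0$ and $S_2$ and use $v$ in place of $u$.
\end{itemize}
The samples have expected total size at most $3\beta^9n$. By Markov's inequality, some choice has total size at most $9\beta^9n$ and $\sum_{c\in X}|z(c)-y_0(c)|=O(\beta^{2.5}n^2)\le\beta^2n^2/8$. Since $|w|\le1$, this proves the claim.

\paragraph{Running time.}
In every case the gain is at least $\beta^{34}n/16$, and the hint has size at most $\beta$ times the gain. So there are at most $16\beta^{-34}$ rounds, and all hints together form a subset of $X\times[64\beta^{-34}]$ of size at most $\beta n$. At the end $\|w\|^2<\beta n$, so $\{c:\mu(c)\ge1/2\}$ differs from $A$ in at most $4\beta n$ places.

We enumerate the sequence of cases, the hints, and these last corrections. There are $2^{O(\beta n\log(1/\beta))}$ possibilities. Each round adds polynomially many bits to the rational values of $\mu$, so each possibility is simulated and verified in polynomial time.
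\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $i$ be the largest integer with $\lambda\le2^{-21780i}n$. If $i$ is below a sufficiently large constant, then $\lambda=\Omega(n)$ and Corollary~\ref{cor-exp} suffices. Otherwise, run Theorem~\ref{thm-refine} with $\beta=2^{-110i}$ on every set produced by Theorem~\ref{thm-cont}. The time is $2^{O(i2^{-i}n+\sqrt n\log n)}$, and $i2^{-i}=O((\lambda/n)^{1/22000})$.
\end{proof}

\subsection{Application to Difference Sets and Distinct Distances}

\begin{corollary}\label{cor-ds}
An abelian group has at most $2^{O(n^{1-\delta}\lambda^\delta)}$ difference sets of size $n$ and index $\lambda\ge1$.
\end{corollary}
\begin{proof}
All of them have the same function $r$, and the group has order at most $n^2$. The running time in Theorem~\ref{thm-main} bounds the number that contain $0$.
\end{proof}

When $\lambda=1$, no filter is needed.

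\begin{theorem}\label{thm-sidon}
If $\lambda=1$, all solutions can be listed in $2^{O(n^{2/3}\log^{4/3}n)}$ time.
\end{theorem}
\begin{proof}
For $S\subseteq D$, let
\[ Z(S)=S\cup\{c\in D:\ c-s\in D\setminus(S-S)\text{ for all }s\in S\}. \]
Nonzero differences of $A$ have unique representations, so $S\subseteq A$ implies $A\subseteq Z(S)$.

Fix $c\in D\setminus A$. For $a\in A$, let $T_a=\{a\}$ if $c-a\notin D$. Otherwise, let $T_a=\{a,a',a''\}$, where $c-a=a'-a''$ with $a',a''\in A$. If $T_a\subseteq S\subseteq A$, then $c\notin Z(S)$.

An element of $A$ plays the role of $a$ once. It plays the role of $a'$ at most once, because $c-a'=a-a''\ne0$ determines $a$. It plays the role of $a''$ at most twice, because $a+a'=c+a''$ determines the pair $\{a,a'\}$. Each $T_a$ therefore meets at most $9$ others, and at least $n/10$ of these sets are pairwise disjoint.

For large $n$, a $p$-sample of $A$ with $p^3=30\ln n/n$ contains one of them with probability at least $1-n^{-3}$. By a union bound over $c$, some $S\subseteq A$ of size at most $2pn$ has $Z(S)=A$. We try all subsets of $D$ up to that size.
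\end{proof}

\section{Proof of the Extraction Theorem and Covering Corollary}\label{sec-extract}

The cubic probe can be very noisy at an individual point, so we cannot rely on concentration. Instead we show that the noise has a constant chance of not pushing its value down.

\subsection{A One-Sided Sampling Lemma}

\begin{lemma}\label{lem-one}
Let $0<p\le1/2$ and $\tau\ge0$. Let $t_1,\ldots,t_m\ge-\tau$, and let $\xi_1,\ldots,\xi_m$ be independent $0$-$1$ variables with mean $p$. Then
\[ \Pr\Bigl[\sum_j t_j(1-\xi_j/p)\ge-\tau/p\Bigr]\ge\gamma_0:=1/600. \]
\end{lemma}
\begin{proof}
First let $Z$ be a sum of independent mean-zero variables, each at most $M$ in absolute value. We show that $\Pr[Z\ge-M/4]\ge1/268$. Let $s^2=\Ex Z^2$. If $s\le M/8$, this follows from Chebyshev's inequality. Otherwise $\Ex Z^4\le3s^4+M^2s^2\le67s^4$, and H\"older's inequality gives $\Ex|Z|\ge s/\sqrt{67}$. Since $\Ex\max(Z,0)=\Ex|Z|/2$, Cauchy--Schwarz gives $\Pr[Z>0]\ge1/268$.

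Now let $k=\lfloor1/(2p)\rfloor\ge1/(4p)$. If at most $k$ of the $t_j$ exceed $\tau$, let $H$ be the set of their indices and put $T=\tau$. Otherwise, let $H$ index the $k$ largest $t_j$, and let $T$ be the smallest of these. In both cases $|t_j|\le T$ for $j\notin H$, and
\[ \sum_{j\in H}t_j-T/(4p)\ge-\tau/p. \]
With probability at least $1-kp\ge1/2$, we have $\xi_j=0$ for all $j\in H$. Independently, the first paragraph with $M=T/p$ shows that the other terms sum to at least $-T/(4p)$ with probability at least $1/268$.
\end{proof}

\subsection{Proof of the Extraction Theorem}

Set
\[ p=\alpha^3,\quad\eta=\alpha^{12},\quad q=\alpha^{26},\quad L=\alpha^{-75}. \]
Given $\sigma=(S,S_0,S_1,S_2)$, form the probes $x$ and $y$ with $w$ taken to be $1$ on $S$ and $S_0$. Define
\[ Y_\alpha(\sigma)=\{c\in D:\ x(c)\ge\eta/4\ \text{ or }\ y(c)\ge\alpha n/4\}. \]
This map does not depend on $B$. To find a good $\sigma$, apply the Probe Lemma with $W=B$ and $w=1_B$.

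\paragraph{The structured case: $\ip h{1_B}\ge\eta n$.}
Take $S_0=S_1=S_2=\emptyset$, so that $y=0$. Let $B'=\{c\in B:h(c)\ge\eta/2\}$. Then $\eta n/2\le\sum_{c\in B'}h(c)\le\sqrt{|B'|n}$, and so $|B'|\ge\alpha^{24}n/4$.

By Markov's inequality, some $S$ has $|S|\le3\alpha^{26}n$ and $\|x-h\|^2\le3\alpha^{49}n$. For this $S$, at most $48\alpha^{25}n$ points have $|x-h|>\eta/4$. Hence $|Y\cap B|\ge\alpha^{24}n/8$, which gives (ii) and (iii). Finally, $\|x\|^2\le4n$ gives $|Y|\le64\alpha^{-24}n$, which gives (i).

\paragraph{The unstructured case: $\ip h{1_B}<\eta n$.}
Take $S=\emptyset$, so that $x=0$. The Probe Lemma gives $\Ex\|e\|^2\le2\eta n$. Fix $c\in B$ and put $\tau=4n\sqrt{\eta/p}$, so that $\tau/p=4\alpha^{3/2}n$. We expose the three samples one at a time.

\begin{enumerate}
\item With probability at least $1/2$, the sample $S_0$ satisfies $\|e\|^2\le4\eta n$. Since $g_0*f\ge0$, we then have $u\ge-\|e\|\sqrt n\ge-\tau$ everywhere.

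\item Given such an $S_0$, Lemma~\ref{lem-one} shows that the first sum in~\eqref{eq-y} is at least $-\tau/p$ with probability at least $\gamma_0$ over $S_2$. Also, by Chebyshev's inequality, the conditions
\[ |S_2|\le4pn,\qquad |S_0\cap S_2|\ge p^2|B|/2 \]
fail with overall probability $O(1/(p^2\alpha n))\le\gamma_0/4$. So all requirements so far hold with probability at least $\gamma_0/4$. When they hold, $\|e\|\,\|g_2\|\le\tau$. Since $g_0*\tilde g_2\ge0$, it follows that $v\ge-\tau$ everywhere, and that
\[ v(0)\ge|S_0\cap S_2|/p^2-\tau\ge\alpha n/2-\tau. \]

\item Fix such $S_0$ and $S_2$. With probability $1-p\ge1/2$ we have $c\notin S_1$, and then the term $a=c$ in the second sum of~\eqref{eq-y} equals $v(0)$. Independently, by Lemma~\ref{lem-one}, the other terms of that sum total at least $-\tau/p$ with probability at least $\gamma_0$.
\end{enumerate}
Thus, with probability at least $\gamma:=\gamma_0^2/8$,
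\[ y(c)\ge\alpha n/2-3\tau/p\ge\alpha n/4. \]
This holds for every $c\in B$, so $\Ex|Y\cap B|\ge\gamma|B|$. As $|Y\cap B|\le|B|$, we get $|Y\cap B|\ge\gamma|B|/2\ge\gamma\alpha n/2$ with probability at least $\gamma/2$.

On the other hand, the Probe Lemma gives $\Ex|Y|\le16\,\Ex\|y\|^2/(\alpha n)^2\le48\alpha^{-83}n$. The samples have expected total size at most $3\alpha^3n$. Each of these two quantities exceeds $8/\gamma$ times its bound with probability at most $\gamma/8$. Hence some choice of samples has
\[ |Y|\le384\alpha^{-83}n/\gamma,\qquad|Y\cap B|\ge\gamma\alpha n/2,\qquad|S_0|+|S_1|+|S_2|\le24\alpha^3n/\gamma. \]
For small enough $\alpha_0$, these imply (i)--(iii). \qed

\subsection{Proof of the Covering Corollary}

Start with $B_1=A$. While $|B_j|\ge\alpha n$, apply the Extraction Theorem to $B_j$ to get $\sigma_j$ and $Y_j$, and set $B_{j+1}=B_j\setminus Y_j$. Let $R$ be the remainder, so $|R|<\alpha n$.

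By (ii), there are at most $\alpha^{-25}$ rounds. The sets $Y_j\cap B_j$ are disjoint subsets of $A$, so by (iii) the quadruples have total size at most $\alpha n$. Store them in $F$ using four labels per round, and store $R$ under one further label. Then $|F|\le2\alpha n$.

The map $X_\alpha$ reads off the quadruples and returns $R\cup\bigcup_jY_\alpha(\sigma_j)$; unused labels contribute nothing. This set contains $A$. By (i), its size is at most $\alpha n+\alpha^{-109}n\le\alpha^{-110}n$. \qed

\section{Proof of the Filter Lemma}\label{sec-filter}

The group may be too large for a Fourier transform, so we take $\hat\psi$ to be a low-degree polynomial in $Q$. Let $m=\lceil\sqrt{n/L}\,\rceil$, so that $m^2\ge n/L$ and $m^2-1\le3n/L$. Define $\phi$ on $[0,n^2]$ by the normalized Fej\'er kernel
\[ \phi(n^2\sin^2\vartheta)=\Bigl(\frac{\sin m\vartheta}{m\sin\vartheta}\Bigr)^2=\frac1{m^2}\sum_{j,k\in[m]}\cos\bigl(2(j-k)\vartheta\bigr). \]
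By the Chebyshev recurrence, $\phi$ is a rational polynomial of degree $m-1$, and its coefficients can be computed in polynomial time. Clearly $0\le\phi\le1$. For $t=n^2\sin^2\vartheta$, the first expression gives $t\phi(t)\le n^2/m^2\le Ln$. The second gives
\[ 1-\phi(t)=\frac2{m^2}\sum_{j,k}\sin^2\bigl((j-k)\vartheta\bigr)\le\frac{2\sin^2\vartheta}{m^2}\sum_{j,k}(j-k)^2=\frac{(m^2-1)\,t}{3n^2}\le\frac t{Ln}. \]

Let $\psi=\phi(r)$, where powers of $r$ are convolution powers. Then $\hat\psi=\phi(Q)$, so $0\le\hat\psi\le1$ and $\hat\psi Q\le Ln$. Also $\int\hat\omega\le\int Q/(Ln)=1/L$.

A value of the $j$-th convolution power of $r$ is a sum over $D^j$. For $j<m$ it can be evaluated in $n^{O(m)}=2^{O(\sqrt n\log n)}$ time and polynomial space. The table has at most $n^8$ entries. \qed

\section{Final Remarks}

The beltway problem has a single-exponential algorithm, and a subexponential one unless some distance occurs $\Omega(n)$ times. We have not shown that $2^{O(n)}$ is optimal. The following case shows what remains:
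\begin{quote}
Can a subset of $\Z/N\Z$ of size about $N/2$ be recovered from its autocorrelation in worst-case $2^{o(N)}$ time?
\end{quote}
Here the cover is already of linear size, and the noise in our probes exceeds the signal. A positive answer would probably need algebraic methods such as those of~\cite{HS04}.

Our exponents are far from tight. Theorem~\ref{thm-sidon} and the variance of the cubic probe both suggest that Theorem~\ref{thm-main} may hold with $\delta=1/3$, up to logarithmic factors in $n/\lambda$. It would also be interesting to find an extraction theorem for unlabeled Euclidean distances in the plane, where the convolution structure is no longer available.

\begin{thebibliography}{99}\small
\bibitem{BS94} A. Balog and E. Szemer\'edi. A statistical theorem of set addition. \emph{Combinatorica} 14, 1994.
\bibitem{BMS15} J. Balogh, R. Morris, and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28, 2015.
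\bibitem{CL15} T. M. Chan and M. Lewenstein. Clustered integer 3SUM via additive combinatorics. In \emph{Proc. STOC}, 2015.
\bibitem{CS10} E. Croot and O. Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{ELB18} V. Elser, T.-Y. Lan, and T. Bendory. Benchmark problems for phase retrieval. \emph{SIAM J. Imaging Sci.} 11, 2018.
\bibitem{Fei06} U. Feige. On sums of independent random variables with unbounded variance and estimating the average degree in a graph. \emph{SIAM J. Comput.} 35, 2006.
\bibitem{Fom16} E. Fomin. A simple approach to the reconstruction of a set of points from the multiset of $n^2$ pairwise distances in $n^2$ steps for the sequencing problem, I and II. \emph{J. Comput. Biol.} 23, 2016.
\bibitem{Gow01} W. T. Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.} 11, 2001.
\bibitem{HS04} N. Howgrave-Graham and M. Szydlo. A method to solve cyclotomic norm equations $f*\bar f$. In \emph{Proc. ANTS}, 2004.
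\bibitem{HD21} S. Huang and I. Dokmani\'c. Reconstructing point sets from distance distributions. \emph{IEEE Trans. Signal Process.} 69, 2021. arXiv:1804.02465.
\bibitem{KW82} D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41, 1982.
\bibitem{KLRS15} Y. Kohayakawa, S. J. Lee, V. R\"odl, and W. Samotij. The number of Sidon sets and the maximum size of Sidon sets contained in a sparse random set of integers. \emph{Random Structures Algorithms} 46, 2015.
\bibitem{LSS03} P. Lemke, S. S. Skiena, and W. D. Smith. Reconstructing sets from interpoint distances. In \emph{Discrete and Computational Geometry: The Goodman--Pollack Festschrift}. Springer, 2003.
\bibitem{LW88} P. Lemke and M. Werman. On the complexity of inverting the autocorrelation function of a finite integer sequence, and the problem of locating $n$ points on a line, given the $\binom n2$ unlabelled distances between them. IMA Preprint 453, 1988.
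\bibitem{Pat44} A. L. Patterson. Ambiguities in the X-ray analysis of crystal structures. \emph{Phys. Rev.} 65, 1944.
\bibitem{RS82} J. Rosenblatt and P. D. Seymour. The structure of homometric sets. \emph{SIAM J. Algebraic Discrete Methods} 3, 1982.
\bibitem{ST15} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201, 2015.
\bibitem{Say52} D. Sayre. The squaring method: a new method for phase determination. \emph{Acta Cryst.} 5, 1952.
\bibitem{SSL90} S. S. Skiena, W. D. Smith, and P. Lemke. Reconstructing sets from interpoint distances. In \emph{Proc. SoCG}, 1990.
\end{thebibliography}

\end{document}
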